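\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,geometry}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{fact}{Fact}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\aind}{\alpha_{\mathrm{ind}}}
\newcommand{\acor}{\alpha_{\mathrm{cor}}}
\newcommand{\proofin}[1]{{\normalfont[Proof in Appendix~\ref{#1}]}}

\title{\textsc{The Value of Independence\\ in Combinatorial Auctions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much communication is needed to approximate optimal welfare when $m$ items are sold to $n$ bidders with unrestricted monotone valuations. Fix a ratio $\alpha\le m^{1/2-\varepsilon}$ and let $n$ be at least a constant multiple of $\alpha$. If valuations are drawn independently from a known prior, then $2^{\Omega(m/\alpha^2)}$ bits are necessary and $2^{O(m\log n/\alpha^2)}$ bits are sufficient. In particular, polynomial communication cannot beat the ratio $m^{1/2-o(1)}$, even for identically distributed bidders. The upper bound is attained in an equilibrium of a sequential auction that is ex post individually rational and pays no subsidies. If valuations may be correlated, the requirement is $2^{\Theta(m/\alpha)}$ bits, which improves Nisan's lower bound of $2^{\Omega(m/\alpha^2)}$.
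\end{abstract}

\section{Introduction}\label{sec:intro}

An auction can only act on what bidders tell it. With $m$ items for sale, a bidder has a value for each of $2^m$ bundles, and most of these values must go unreported. When items are complements, the resulting loss can be large. \citet{Nisan2002} and \citet{NisanSegal2006} showed that guaranteeing a $1/\alpha$ share of the optimal welfare takes $2^{\Omega(m/\alpha^2)}$ bits. An auction with polynomial communication therefore loses a factor of about $\sqrt m$.

Does this conclusion apply to the markets that auction theory usually studies? Its proof gives the bidders carefully correlated valuations, whereas the standard Bayesian model draws them independently from a known prior. The distinction is known to matter. For subadditive bidders, one round of short messages yields a constant share of the optimal welfare under independence \citep{FFGL2013}, but only a polynomially small share under correlation \citep{DNO2014}. For unrestricted valuations, it has to our knowledge been open whether independence removes the $\sqrt m$ barrier. The trade-off without independence has also been open: the best known mechanism uses $2^{O(m/\alpha)}$ bits \citep{QiuWeinberg2024}, far more than Nisan's lower bound. In this article, we answer both questions.

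An example conveys the answer. A seller can divide the items into $k$ lots according to any one of $t$ plans, and lots from different plans always overlap. Each of $k$ bidders privately accepts some of the plans and wants one lot from a plan she accepts. If some plan is accepted by everyone, all $k$ bidders can be served. To serve even two of them, the seller must find a plan that both accept. With correlated valuations, the unanimous plan may be the only such plan, and finding it takes roughly $t$ bits. With independent valuations, it is harder to hide. If each bidder accepts each plan with probability $1/q$, a unanimous plan is likely to exist only when $q$ is at most about $t^{1/k}$. Two bidders then agree after about $t^{1/k}$ proposals. Independence thus divides the logarithm of the required communication by $k$, which is also the welfare ratio at stake. We show that this example is essentially the worst case in both models.

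\subsection{Our Contribution}

We consider $n$ bidders with monotone valuations and a budget of $2^\gamma$ bits. Protocols may be interactive, randomized and tailored to the prior. Table~\ref{tab:summary} summarizes the results.

First, we give a protocol with approximation ratio $O(\sqrt{m\log n/\gamma})$ for every product prior (Theorem~\ref{thm:upper}). Each bidder speaks once and revises a list of candidate allocations. The analysis rests on an information inequality: among a random $\rho$-fraction of the bidders, the optimal bundles of earlier bidders carry only $O(\rho^2m\log n)$ bits of information about the valuations of later ones. The protocol is an equilibrium of an auction in which winners pay a fraction of their bids (Theorem~\ref{thm:mechanism}).

Second, we prove a matching lower bound, even for identically distributed bidders (Theorem~\ref{thm:lower-ind}). It equals $\Omega(\sqrt{m/\gamma})$ once $\gamma$ exceeds a threshold of order $m^{o(1)}$, so that the two bounds differ by a factor $O(\sqrt{\log n})$. Below this threshold, and hence for polynomial communication, it equals $m^{1/2-o(1)}$. Independence does not remove the $\sqrt m$ barrier.

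Third, for correlated priors and worst-case inputs, we raise the lower bound to $\Omega(\min\{m/\gamma,\,m^{1/2-o(1)}\})$ (Theorem~\ref{thm:lower-cor}). Without independence, $2^{\sqrt m}$ bits are therefore hardly more useful than polynomially many. For larger budgets, the dominant-strategy mechanism of \citet{QiuWeinberg2024} is optimal up to a constant factor among all protocols.

\begin{table}[ht]
\centering
\begin{tabular}{lccc}
\toprule
Valuations & Earlier lower bound & Earlier upper bound & This article\\
\midrule
Independent & $0$ & $\min\{1/2,\,1-\theta\}$ & $(1-\theta)/2$\\
Correlated & $(1-\theta)/2$ & $\min\{1/2,\,1-\theta\}$ & $\min\{1/2,\,1-\theta\}$\\
\bottomrule
\end{tabular}
\caption{The exponent $x$ in the optimal ratio $m^{x+o(1)}$ with $2^{m^\theta}$ bits, for fixed $0<\theta<1$ and $\sqrt m\le n\le m^{O(1)}$.}
\label{tab:summary}
\end{table}

\subsection{Related Literature}

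Our work connects the communication complexity of auctions with Bayesian auction design, extremal set theory and online allocation.

The closest work is that of \citet{Nisan2002} and \citet{NisanSegal2006}, whose valuations built from overlapping partitions we use in both lower bounds. The latter article also treats expected welfare and rules out near-optimal approximation for two independent bidders. A ratio of $O(\sqrt m)$ is attainable with polynomial communication \citep{LOS2002,BlumrosenNisan2005}. The trade-off $\Theta(m/\gamma)$ was established for maximal-in-range mechanisms by \citet{QiuWeinberg2024} and for deterministic dominant-strategy mechanisms by \citet{Qiu2026}. Their lower bounds exploit the restriction on the mechanism, whereas ours apply to all protocols.

Under independence, simple auctions and online rules achieve constant ratios when there are no complements \citep{FFGL2013,FGL2015,CorreaCristi2023}. \citet{Roughgarden2014} turns communication lower bounds into bounds on the worst approximate equilibrium of an auction. Because our hard prior is a product, our bound applies to the best equilibrium of the standard Bayesian game as well.

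Set disjointness and set intersection under product distributions have been studied by \citet{BFS1986}, \citet{BFM2018} and \citet{DOR2021}. We need a bound of this kind for sets that have many common elements, and we derive it by a short reduction.

The plans in our example are \emph{qualitatively independent partitions}. \citet{GKV1993} determined their growth rate for a fixed number of blocks. We need the number of blocks to grow almost as fast as $\sqrt m$. \citet{FPT2026} construct such partitions from cyclic shifts and from integer points on a sphere \citep[cf.][]{Behrend1946} to obtain lower bounds for prophet inequalities. Lemma~\ref{lem:partitions} is a version of their construction, which we prove with the parameters we need. Given that lemma, the correlated lower bound follows by Nisan's argument.

Finally, Theorem~\ref{thm:upper} is a prophet inequality for an online algorithm that keeps several solutions in parallel, a model studied by \citet{HIMT2002} and closely tied to advice complexity \citep[see][]{Mikkelsen2016}. The quantity we bound is a form of directed information \citep{Massey1990}, and the link between relative entropy and sample size is familiar from importance sampling \citep{ChatterjeeDiaconis2018}. Our payments adapt those of \citet{Groves1973} and their dynamic versions \citep{ParkesSingh2003,BergemannValimaki2010}.

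\medskip
Section~\ref{sec:model} sets out the model. Section~\ref{sec:upper} presents the auction for independent valuations, Section~\ref{sec:lower} gives the lower bounds, and Section~\ref{sec:conclusion} concludes. Proofs are in the appendix.

\section{Market Model and Communication}\label{sec:model}

There are $n\ge2$ bidders and a set of items $[m]=\{1,\dots,m\}$. Bidder $i$ privately knows her valuation $v_i:2^{[m]}\to\{0,\dots,2^b-1\}$, which is monotone and has $v_i(\emptyset)=0$. The parameter $b\ge1$ is the number of bits in a value. An \emph{allocation} is a tuple of disjoint bundles $(S_1,\dots,S_n)$, and its \emph{welfare} is $\sum_iv_i(S_i)$. The largest welfare at the profile $v=(v_1,\dots,v_n)$ is $\opt(v)$. The profile is drawn from a commonly known prior. In a \emph{product prior}, the $v_i$ are independent; one bidder's values for different bundles may still be related in any way. Logarithms have base two.

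In a \emph{protocol}, bidders write bits on a public blackboard and may use public and private coins. The blackboard and the public coins determine who writes next and, at the end, the allocation. At most $2^\gamma$ bits are written in any execution. Computation is unrestricted.

\begin{assumption}[Budget]\label{ass:budget}
The number $\gamma$ is an even integer with $2\log\big(n(2m+b)\big)\le\gamma\le m$.
\end{assumption}

The assumption permits polynomial communication. It implies $n^2\le2^\gamma$ and $\gamma\ge8$.

\begin{definition}[Optimal ratios]
The \emph{ratio} of a prior with $\E[\opt(v)]>0$ is $\E[\opt(v)]$ divided by the largest expected welfare of a protocol. For given $n,m,b,\gamma$, let $\aind$ be the supremum of the ratio over product priors, and let $\acor$ be its supremum over all priors.
\end{definition}

Selling all items to the bidder who values them most shows that $1\le\aind\le\acor\le n$. A lower bound on $\acor$ also applies to the worst-case ratio of randomized protocols. We use two known results.

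\begin{fact}[Worst-case upper bounds]\label{fact:upper}
Let $n$ and $b$ be polynomial in $m$. There is an $O(\sqrt m)$-approximate protocol with polynomial communication \citep{BlumrosenNisan2005}. For $g=\Omega(\log m)$, there is a deterministic, dominant-strategy, $O(m/g)$-approximate mechanism with $2^{O(g)}$ communication \citep{QiuWeinberg2024}. Both guarantees hold at every profile.
\end{fact}

\begin{fact}[Set disjointness; \citealp{KS1992,Razborov1992} for $k=2$, and \citealp{Gronemeier2009}]\label{fact:disj}
There is a constant $c_0>0$ with the following property. Suppose that $k\ge2$ players hold subsets of $[t]$. The sets are either pairwise disjoint or \emph{uniquely intersecting}, meaning that one element belongs to all of them and they are otherwise pairwise disjoint. Every randomized blackboard protocol that distinguishes the two cases with error at most $1/3$ uses at least $c_0t/k$ bits.
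\end{fact}

\section{List Auctions for Independent Valuations}\label{sec:upper}

A seller who approaches bidders in turn must decide what to offer early bidders before learning what later bidders need. Communication lets her postpone this decision by keeping many allocations open. We first show how much welfare this secures and then add payments.

\subsection{Keeping Many Allocations Open}

Bidders move in the order $1,\dots,n$. Before bidder $i$ moves, a \emph{candidate} consists of disjoint bundles $S_j$ and bids $\beta_j\in\{0,\dots,2^b-1\}$ for all $j<i$. Its \emph{total} is the sum of these bids. A \emph{list} has $N$ slots, each holding one candidate.

\begin{definition}[List protocol]
The initial list $L_1$ holds $N$ empty candidates. In a \emph{move}, bidder $i$ fills each slot of a new list by naming a candidate on the current list, a bundle disjoint from that candidate's bundles, and a bid. The bundle and the bid are appended to a copy of the named candidate. After bidder $n$ moves, the first candidate with the highest total wins.
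\end{definition}

A move is \emph{truthful} if each bid equals the bidder's value for the corresponding bundle. To \emph{pass} is to keep every candidate in its slot and append an empty bundle and a zero bid. Write $L\circ a$ for the list obtained from $L$ by the move $a$. For a product prior, define the continuation values
\begin{equation}\label{eq:bellman}
V_{n+1}(L)=\text{highest total in }L,\qquad
V_i(L)=\E_{v_i}\Big[\max_{a\text{ truthful}}V_{i+1}(L\circ a)\Big].
\end{equation}
In the \emph{optimal list protocol}, each bidder makes a truthful move that attains this maximum, with ties broken in a fixed way. The protocol is deterministic, and its expected welfare is $V_1(L_1)$.

\begin{theorem}\label{thm:upper}\proofin{app:upper}
For every product prior and every integer $4\le g\le m$, the optimal list protocol with $N=2^g$ slots has expected welfare at least
\[
\frac1{136}\sqrt{\frac{g}{m\log(en)}}\;\E[\opt(v)].
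\]
Consequently, $\aind\le200\sqrt{m\log(en)/\gamma}$.
\end{theorem}

To see where the square root comes from, select each bidder with probability $\rho$. In the optimal allocation, the selected bidders hold a $\rho$-share of the welfare and a $\rho$-share of the items. Their bundles can therefore be described with about $\rho m\log n$ bits. Since valuations are independent, this is a total budget for what the bundles reveal about all $n$ valuations. Only a $\rho$-share of that budget concerns later bidders who are themselves selected. A rule that draws each bundle without seeing later valuations thus lacks only about $\rho^2m\log n$ bits. A list with $2^g$ independent attempts makes up for them when $\rho^2m\log n$ is of order $g$.

The rule in this argument sees the full valuations of all earlier bidders, which would be too long to communicate. Independence helps a second time here. Past valuations say nothing about future ones, so an optimal move depends on the past only through the list.

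\subsection{Incentives and Payments}

A bidder might prefer to discard candidates that are good for others, or to inflate her bids. Both temptations disappear if her expected payment equals the expected loss that her move imposes on everyone else.

Fix bidder $i$, a list $L$ and a move $a$, and suppose that later bidders follow the optimal list protocol. Let $B(L,a)$ be her expected bid in the winning candidate, and let $O(L,a)$ be the expected sum of the other bids in that candidate. With $a_0$ denoting a pass, define
\[
\pi(L,a)=V_{i+1}(L\circ a_0)-O(L,a).
\]

\begin{definition}[List auction]
The \emph{list auction} runs the list protocol, allowing bidder $i$ any move $a$ with $V_{i+1}(L\circ a)\ge V_{i+1}(L\circ a_0)$. She pays her bid in the winning candidate multiplied by $\pi(L,a)/B(L,a)$. If $B(L,a)=0$, she pays nothing.
\end{definition}

Charging in proportion to the winning bid is the usual way to turn an interim participation guarantee into an ex post one.

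\begin{theorem}\label{thm:mechanism}\proofin{app:mechanism}
For every product prior, following the optimal list protocol is a perfect Bayesian equilibrium of the list auction. In this equilibrium, each bidder always pays an amount between zero and her value for the bundle she receives.
\end{theorem}

The payments are determined by the prior and the blackboard, so they require no further communication.

\section{The Limits of Communication}\label{sec:lower}

We now show that no protocol does substantially better than the list auction, and that its guarantee fails under correlation. Both results use the market from the introduction.

\subsection{Markets with Incompatible Plans}

A \emph{plan} is a partition of the items into $k$ non-empty blocks. Two plans are \emph{qualitatively independent} if every block of one meets every block of the other. For $x\ge2$, let
\[
\lambda(x)=(64y)^{y},\qquad\text{where }y=\sqrt{\log x}+3.
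\]
The function $\lambda$ is increasing, and $\lambda(x)=x^{o(1)}$.

\begin{lemma}[cf.\ \citealp{FPT2026}]\label{lem:partitions}\proofin{app:partitions}
Let $k\ge2$ be a power of two and let $\ell\ge1$ be an integer. If $m\ge3k\big(\ell+k\lambda(k)\big)$, there are $2^\ell$ pairwise qualitatively independent plans with $k$ blocks each.
\end{lemma}

Number these plans $1,\dots,t$, where $t=2^\ell$. A set $X_i\subseteq[t]$ of accepted plans defines the valuation
\begin{equation}\label{eq:valuation}
v_i(S)=\begin{cases}1&\text{if $S$ contains a block of some plan in $X_i$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
Call a bidder \emph{served} if her value for her bundle is one. If $k$ bidders accept a common plan, all of them can be served. Conversely, blocks of different plans intersect, so
\begin{equation}\label{eq:served}
\text{if two bidders $i$ and $j$ are both served, then }X_i\cap X_j\neq\emptyset.
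\end{equation}

\subsection{Independent Valuations}

\begin{theorem}\label{thm:lower-ind}\proofin{app:lower-ind}
There is an absolute constant $c>0$ such that
\[
\aind\ge c\cdot\min\left\{n,\ \sqrt{\frac{m}{\gamma+\lambda(m)}}\right\}.
\]
The bound holds even for identically distributed bidders with values in $\{0,1\}$.
\end{theorem}

Each bidder accepts each plan with probability $1/q$, where $q$ is a fixed power of the budget $2^\gamma$. With $t=q^k$ plans, it is likely that $k$ bidders can be served. Any two bidders then have very many plans in common, and we must show that they are nevertheless unlikely to find one. We do so by generating their sets from a much smaller instance of set disjointness, in such a way that every common plan is a copy of the one common element.

The construction needs $\log t$ to be of order $k\gamma$. Random partitions, as used by \citet{Nisan2002}, would require about $k^3\gamma$ items and give only the bound $(m/\gamma)^{1/3}$. Lemma~\ref{lem:partitions} brings the number of items down to about $k^2\gamma$.

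Consider any mechanism in which the bidders send at most $2^\gamma$ bits. Together with any strategy profile, it defines a protocol. Theorem~\ref{thm:lower-ind} therefore bounds the welfare in every equilibrium of every such mechanism. For $\gamma\ge\lambda(m)$ and $n\ge\sqrt{m/\gamma}$, no mechanism improves on the guarantee of the list auction by more than a factor $O(\sqrt{\log n})$.

\subsection{Correlated Valuations}

With correlation, a common plan can be planted. It then suffices that $\log t$ is of order $\gamma$, which leaves room for more blocks.

\begin{theorem}\label{thm:lower-cor}\proofin{app:lower-cor}
There is an absolute constant $c>0$ such that
\[
\acor\ge c\cdot\min\left\{n,\ \frac m\gamma,\ \sqrt{\frac{m}{\lambda(m)}}\right\}.
\]
\end{theorem}

For $\gamma\ge\sqrt{m\lambda(m)}$ and $n\ge m/\gamma$, this matches the dominant-strategy mechanism in Fact~\ref{fact:upper}. In that range, allowing randomization and dropping all incentive constraints improves the worst-case ratio by at most a constant factor. We close by stating the results in terms of the communication needed for a target ratio.

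\begin{corollary}\label{cor:tradeoff}\proofin{app:lower-cor}
There is an absolute constant $c_1$ with the following property. Fix $\varepsilon>0$, let $n$ and $b$ be polynomial in $m$, and let $1\le\alpha\le\min\{m^{1/2-\varepsilon},\,n/c_1\}$. As $m\to\infty$, the number of bits needed to attain the ratio $\alpha$ is
\begin{enumerate}
\item between $2^{\Omega(m/\alpha^2)}$ and $2^{O(m\log n/\alpha^2)}$ for the worst product prior;
\item $2^{\Theta(m/\alpha)}$ for the worst correlated prior, and likewise for worst-case inputs.
\end{enumerate}
\end{corollary}

\section{Conclusion}\label{sec:conclusion}

The value of independence depends on how much bidders can say. With polynomial communication, the optimal ratio is $m^{1/2-o(1)}$ with or without it. With $2^{\sqrt m}$ bits, the ratio falls to $m^{1/4+o(1)}$ for independent bidders and stays at $m^{1/2-o(1)}$ for correlated ones. The gain is available in equilibrium, in an auction that approaches each bidder once.

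Some questions are left open. Our bounds for product priors differ by a factor $O(\sqrt{\log n})$, and both lower bounds lose a factor $m^{o(1)}$ at small budgets. The list auction needs the prior, and we make no claim that it is computationally efficient. We also do not know whether its guarantee can be attained in dominant strategies.

\appendix

\section{Proofs for Section~\ref{sec:upper}}

There are finitely many valuations and allocations, so all entropies below are finite. We write $H$ for entropy, $I$ for mutual information and $\KL$ for relative entropy. For a set $R$ of bidders, let $v_R=(v_i)_{i\in R}$ and $S_R=(S_i)_{i\in R}$. Throughout this appendix, the prior is a product.

\subsection{Proof of Theorem~\ref{thm:upper}}\label{app:upper}

We combine three lemmas. The first lets us analyze rules that see earlier valuations, the second bounds the information that such a rule lacks, and the third deals with large values.

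An \emph{online rule} starts from a list before some bidder $i$ and makes a truthful move for each bidder $j\ge i$. The move for $j$ may depend on $v_i,\dots,v_j$ and on randomness that is independent of the valuations.

\begin{lemma}\label{lem:online}
Under any online rule that starts from the list $L$ before bidder $i$, the expected highest total in the final list is at most $V_i(L)$. The optimal list protocol attains this bound.
\end{lemma}

\begin{proof}
Let $L_j$ be the list before bidder $j$. It is determined by $v_i,\dots,v_{j-1}$ and the randomness of the rule, so it is independent of $v_j$. By \eqref{eq:bellman},
\[
\E[V_{j+1}(L_{j+1})]\le\E\Big[\max_{a\text{ truthful}}V_{j+1}(L_j\circ a)\Big]=\E[V_j(L_j)],
\]
with equality for the optimal list protocol. Apply this for $j=i,\dots,n$.
\end{proof}

Next, let $S=(S_1,\dots,S_n)$ be an allocation of all the items that is a function of $v$. Fix $R\subseteq[n]$, and put $R_j=R\cap\{1,\dots,j-1\}$ for every $j\in[n]$. Let $P_R$ be the joint law of $(v_R,S_R)$.

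The \emph{sequential sampler} observes $v_R$ and draws bundles $s_j$ for $j\in R$ in increasing order. It draws $s_j$ from the conditional law of $S_j$ under $P_R$, given the observed values of $v_{R_j}$ and $v_j$ and given $S_{R_j}=s_{R_j}$. If this conditioning event has probability zero, it sets $s_j=\emptyset$. The sampled bundles are disjoint, and $s_j$ is drawn without looking at later valuations. Let $Q_R$ be the joint law of $v_R$ and the sampled bundles.

\begin{lemma}\label{lem:information}
If $R$ contains each bidder independently with probability $\rho$, then
\[
\E_R\big[\KL(P_R\,\|\,Q_R)\big]\le\rho^2m\log(en).
\]
\end{lemma}

\begin{proof}
For fixed $R$ and every $j\in[n]$, whether or not $j\in R$, define
\[
J_j(R)=I\big(v_j;\,S_{R_j},v_{R_j}\big).
\]
On the support of $P_R$, the two laws factor as
\begin{align*}
P_R(v_R,s_R)&=\prod_{j\in R}P_R(v_j\mid s_{R_j},v_{R_j})\;P_R(s_j\mid s_{R_j},v_{R_j},v_j),\\
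Q_R(v_R,s_R)&=\prod_{j\in R}P_R(v_j)\;P_R(s_j\mid s_{R_j},v_{R_j},v_j).
\end{align*}
Hence $\KL(P_R\|Q_R)=\sum_{j\in R}J_j(R)$. The number $J_j(R)$ depends only on $R_j$, which is independent of the event $j\in R$. Therefore
\begin{equation}\label{eq:first-rho}
\E_R\big[\KL(P_R\|Q_R)\big]=\rho\,\E_R\Big[\sum_{j=1}^nJ_j(R)\Big].
\end{equation}
For fixed $R$, monotonicity of mutual information, independence of the valuations and the chain rule give
\begin{align}
\sum_{j=1}^nJ_j(R)&\le\sum_{j=1}^nI(v_j;\,S_R,v_1,\dots,v_{j-1})\notag\\
&=\sum_{j=1}^nI(v_j;\,S_R\mid v_1,\dots,v_{j-1})=I(v;S_R)\le H(S_R).\label{eq:chain}
\end{align}
To bound the entropy, let $p_{ix}=\Prob[x\in S_i]$, so that $\sum_ip_{ix}=1$ for every item $x$. Let $o_x$ be the owner of $x$ if that owner is in $R$, and a blank symbol otherwise. The variables $(o_x)_{x\in[m]}$ determine $S_R$. Applying $(1-p)\log\frac1{1-p}\le p\log e$ with $p=\sum_{i\in R}p_{ix}$ yields
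\[
H(S_R)\le\sum_xH(o_x)\le\sum_x\sum_{i\in R}p_{ix}\log\frac e{p_{ix}}.
\]
Since $\sum_{i=1}^np_{ix}\log(e/p_{ix})\le\log(en)$, we obtain $\E_R[H(S_R)]\le\rho m\log(en)$. Combining this with \eqref{eq:first-rho} and \eqref{eq:chain} proves the lemma.
\end{proof}

We apply Lemma~\ref{lem:information} to an optimal allocation for truncated values. Let $M=\E[\max_iv_i([m])]$. We may assume $M>0$, since otherwise all valuations vanish. Put $\tau=2M$ and $\bar v_i=\min\{v_i,\tau\}$. From now on, $S$ is a fixed selection of an optimal allocation for $\bar v$; by monotonicity we may take it to allocate all items. Let $w_i=\bar v_i(S_i)$, $Z=\sum_iw_i$ and $\mu=\E[Z]$. Note that $\mu>0$.

\begin{lemma}\label{lem:truncation}
We have $\E[\opt(v)]\le\mu+2M$. If $R$ is as in Lemma~\ref{lem:information} and independent of $v$, then
\[
\Prob\Big[\sum_{i\in R}w_i<\frac{\rho\mu}2\Big]\le\frac{8M}{\rho\mu}.
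\]
\end{lemma}

\begin{proof}
Let $e_i=\max\{v_i([m])-\tau,0\}$, so that $\opt(v)\le Z+\sum_ie_i$. By Markov's inequality, all $e_i$ vanish with probability at least $1/2$. At most one term of $\sum_ie_i\mathbf 1\{e_j=0\text{ for all }j\ne i\}$ is positive, so this sum is at most $\max_iv_i([m])$. Taking expectations and using independence gives $\frac12\sum_i\E[e_i]\le M$. This proves the first claim.

The Efron--Stein inequality states that, for a function $Z$ of independent variables and any functions $Z_i$ that do not depend on the $i$th variable, $\Var Z\le\sum_i\E[(Z-Z_i)^2]$ \citep[Theorem~3.1]{BLM2013}. Let $Z_i$ be the optimal welfare for $\bar v$ without bidder $i$. Then $0\le Z-Z_i\le w_i\le\tau$, so $\Var Z\le\sum_i\E[w_i^2]\le\tau\mu$. The variable $Y=\sum_{i\in R}w_i$ has mean $\rho\mu$, and conditioning on $v$ gives
\[
\Var Y=\rho(1-\rho)\sum_i\E[w_i^2]+\rho^2\Var Z\le\rho\tau\mu.
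\]
By Chebyshev's inequality, $\Prob[Y<\rho\mu/2]\le4\tau/(\rho\mu)=8M/(\rho\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\rho=\frac14\sqrt{g/(m\log(en))}$, which is less than one. By Lemma~\ref{lem:online}, it suffices to give an online rule whose expected highest total is at least $\rho\,\E[\opt(v)]/34$.

\emph{Case 1: $\rho\mu<32M$.} Keep the first slot free of items. Use the second slot to give all items to the bidder who values them most so far; a new best bidder does this by extending the candidate in the first slot. The rule obtains $M$. By Lemma~\ref{lem:truncation}, $\E[\opt(v)]\le32M/\rho+2M\le34M/\rho$.

\emph{Case 2: $\rho\mu\ge32M$.} Draw $R$ as in Lemma~\ref{lem:truncation}. Bidders outside $R$ pass. Bidders in $R$ run one copy of the sequential sampler in each slot, with independent coins, and bid their values. This is an online rule. Given $(R,v_R)$, the final candidates are $N$ independent draws from $Q_R(\cdot\mid v_R)$.

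Let $G$ be the set of tuples $s_R$ with $\sum_{i\in R}v_i(s_i)\ge\rho\mu/2$. Define the following functions of $(R,v_R)$:
\[
p=P_R(G\mid v_R),\qquad p'=Q_R(G\mid v_R),\qquad
\kappa=\KL\big(P_R(\cdot\mid v_R)\,\|\,Q_R(\cdot\mid v_R)\big).
\]
Since $v_i(S_i)\ge w_i$, Lemma~\ref{lem:truncation} gives $\E[1-p]\le1/4$. The laws $P_R$ and $Q_R$ have the same marginal on $v_R$, so Lemma~\ref{lem:information} gives $\E[\kappa]\le g/16$. By Markov's inequality, $\Prob[p<1/2]\le1/2$ and $\Prob[\kappa>g/4]\le1/4$. Thus, with probability at least $1/4$, both $p\ge1/2$ and $\kappa\le g/4$ hold.

On this event, the data-processing inequality for the indicator of $G$ gives
\[
\frac g4\ge\kappa\ge p\log\frac p{p'}+(1-p)\log\frac{1-p}{1-p'}\ge\frac12\log\frac1{p'}-1.
\]
Hence $p'\ge2^{-g/2-2}\ge1/N$, because $g\ge4$. Some candidate then lies in $G$ with probability at least $1-1/e\ge1/2$. The expected highest total is therefore at least $\frac14\cdot\frac12\cdot\frac{\rho\mu}2=\rho\mu/16$. In this case $\E[\opt(v)]\le\mu+2M\le17\mu/16$, so the rule obtains at least $\rho\,\E[\opt(v)]/17$.

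Finally, take $g=\gamma/2$. The list protocol writes $n2^g(g+m+b)\le2^{\gamma/2}n(2m+b)\le2^\gamma$ bits by Assumption~\ref{ass:budget}. The bound on $\aind$ follows from $136\sqrt2<200$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mechanism}}\label{app:mechanism}

Fix bidder $i$, any list $L$ before her turn and any allowed move $a$. Let later bidders follow the optimal list protocol from $L'=L\circ a$. Let $\omega$ be the slot of $L'$ from which the winning candidate descends, and let $T$ be the sum of the later bidders' bids in that candidate.

We first record a comparison. Let $L''$ be another list before bidder $i+1$. Suppose that each slot $z$ of $L'$ is assigned a slot $\sigma(z)$ of $L''$ whose candidate uses a subset of the items used in slot $z$. Then
\begin{equation}\label{eq:copy}
\E\big[\text{total of slot $\sigma(\omega)$ in }L''\big]+\E[T]\le V_{i+1}(L'').
\end{equation}
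For $i=n$, this is the definition of $V_{n+1}$. For $i<n$, an online rule starting from $L''$ can simulate the run from $L'$ and copy its moves, naming $\sigma(z)$ whenever bidder $i+1$ names $z$. The copied moves are feasible and truthful, so \eqref{eq:copy} follows from Lemma~\ref{lem:online}.

\emph{Payments.} Apply \eqref{eq:copy} to $L''=L\circ a_0$, where $\sigma(z)$ is the slot of the candidate that move $a$ extends into slot $z$. The left side is $O(L,a)$, so $\pi(L,a)\ge0$. Moreover, $B(L,a)+O(L,a)=V_{i+1}(L\circ a)$, so the move being allowed means that $\pi(L,a)\le B(L,a)$. Bidder $i$ thus pays between zero and her winning bid. Her expected payment is $\pi(L,a)$, including when $B(L,a)=0$.

\emph{Incentives.} Let $a'$ be the truthful move with the same candidates and bundles as $a$. Let $a^*$ be the move prescribed by the optimal list protocol; it is allowed because passing is truthful. Let $S_i^{\mathrm{win}}$ be the bundle that bidder $i$ receives after playing $a$. Applying \eqref{eq:copy} to $L''=L\circ a'$, with $\sigma$ the identity, bounds her expected utility:
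\begin{align*}
\E[v_i(S_i^{\mathrm{win}})]-\pi(L,a)
&=\E[v_i(S_i^{\mathrm{win}})]+O(L,a)-V_{i+1}(L\circ a_0)\\
&\le V_{i+1}(L\circ a')-V_{i+1}(L\circ a_0)\\
&\le V_{i+1}(L\circ a^*)-V_{i+1}(L\circ a_0).
\end{align*}
Both inequalities are equalities for $a=a^*$. Hence $a^*$ is optimal at every history.

The expectations use the prior over later bidders' valuations. This is the correct belief at every history, because those bidders have not moved and valuations are independent. Beliefs about earlier bidders do not affect payoffs and can be taken to be any that obey Bayes' rule. The strategies therefore form a perfect Bayesian equilibrium. In it, winning bids equal values, which gives the stated bounds on payments. \qed

\section{Proofs for Section~\ref{sec:lower}}

\subsection{Proof of Lemma~\ref{lem:partitions}}\label{app:partitions}

Write $k=2^r$ and let $\Gamma$ be the additive group $\mathbb F_2^r$. Put $s=\lceil\sqrt r\rceil$, $d=s+2$ and $h=2^d$.

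\emph{Two sets of integer points.} The points of $\{0,\dots,h-1\}^d$ have at most $dh^2$ different squared norms. Some norm is therefore shared by at least $h^{d-2}/d=2^{s^2}4^s/(s+2)\ge k$ points. Choose a set $A$ of exactly $k$ such points and a bijection $\eta:A\to\Gamma$. Because the norms are equal,
\begin{equation}\label{eq:sphere}
\langle a,a'\rangle<\langle a,a\rangle\qquad\text{for all distinct }a,a'\in A.
\end{equation}
Let $\Lambda\subset\mathbb Z^d$ be a box with $dh\lceil\ell/(dh)^d\rceil$ points along its first side and $dh$ points along each other side. Then $\ell\le|\Lambda|\le\ell+(dh)^d$. Adding $A$ lengthens each side by fewer than $h$ points, so $|\Lambda+A|\le(1+1/d)^d|\Lambda|\le3|\Lambda|$. With $y=\sqrt r+3\ge d$, we have $d^2\le r+6y$, and thus
\[
(dh)^d=d^d2^{d^2}\le y^y\,2^r\,64^y=k\lambda(k).
\]
The set $\Omega=(\Lambda+A)\times\Gamma$ therefore has at most $3k(\ell+k\lambda(k))\le m$ elements.

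\emph{The plans.} For $F\subseteq\Lambda$ and $z\in\Lambda+A$, define
\[
x_F(z)=\sum_{a\in A:\ z-a\in F}\eta(a).
\]
Plan $F$ gives the element $(z,u)\in\Omega$ the label $u+x_F(z)$. Its blocks are the $k$ label classes, all of which are non-empty.

Take $F\ne F'$ and labels $\xi,\xi'\in\Gamma$. Let $D$ be the symmetric difference of $F$ and $F'$. As $\Gamma$ has characteristic two, $x_F+x_{F'}=x_D$. Choose $a\in A$ with $\eta(a)=\xi+\xi'$, choose $p\in D$ maximizing $\langle a,p\rangle$, and let $z=p+a$. For $a'\in A\setminus\{a\}$, inequality \eqref{eq:sphere} gives $\langle a,z-a'\rangle>\langle a,p\rangle$, so $z-a'\notin D$. Hence $x_D(z)=\eta(a)=\xi+\xi'$. The element $(z,\xi+x_F(z))$ then has label $\xi$ in plan $F$ and label $\xi'$ in plan $F'$.

We have constructed $2^{|\Lambda|}\ge2^\ell$ pairwise qualitatively independent partitions of $\Omega$. Keep $2^\ell$ of them, identify $\Omega$ with a subset of $[m]$, and add the remaining items to an arbitrary block of each plan. \qed

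\subsection{Proof of Theorem~\ref{thm:lower-ind}}\label{app:lower-ind}

Let $C=2^\gamma$, and recall that $n^2\le C$. Fix an integer $K\ge3$ with $2^{K-2}\ge6/c_0$, where $c_0$ is the constant in Fact~\ref{fact:disj}. Then
\begin{equation}\label{eq:K}
C^K\ge6C^2/c_0.
\end{equation}
The main step is a bound that does not depend on the number of plans.

\begin{lemma}\label{lem:pair}
Let $q\ge3$ be an integer. Suppose that valuations are given by \eqref{eq:valuation} and that each bidder accepts each plan independently with probability $1/q$. In any protocol with at most $C$ bits, any two given bidders are both served with probability at most $12C/(c_0q)$.
\end{lemma}

\begin{proof}
Suppose that bidders $i$ and $j$ are both served with probability $\delta>0$. We build a protocol for two-player disjointness. Alice holds $x\subseteq[q]$ and Bob holds $y\subseteq[q]$, with $|x\cap y|\le1$. Alice pads $x$ to a set $x'$ of size exactly $q$ using elements of $\{q+1,\dots,2q\}$. Bob pads $y$ to a set $y'$ of size exactly $q$ using elements of $\{2q+1,\dots,3q\}$. Then $x',y'\subseteq[q^2]$ and $x'\cap y'=x\cap y$.

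With public coins, they draw $u_1,\dots,u_t$ independently and uniformly from $[q^2]$. They set
\[
X_i=\{z\in[t]:u_z\in x'\},\qquad X_j=\{z\in[t]:u_z\in y'\}.
\]
With further public coins, they draw the sets of all other bidders from the prior, together with those bidders' coins. They run the auction protocol, with Alice acting as $i$ and Bob as $j$. Each then announces whether their bidder is served. One such trial costs at most $C+2\le2C$ bits.

If $x\cap y=\emptyset$, then $X_i\cap X_j=\emptyset$, and by \eqref{eq:served} the two bidders are never both served. If $|x\cap y|=1$, then for each plan $z$,
\[
\Prob[z\in X_i]=\Prob[z\in X_j]=\frac1q,\qquad\Prob[z\in X_i\cap X_j]=\frac1{q^2}.
\]
The two acceptance events are thus independent, and they are also independent across plans. The simulated profile has exactly the law of the prior, so both bidders are served with probability $\delta$.

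Alice and Bob run $\lceil2/\delta\rceil\le3/\delta$ independent trials and report an intersection if both bidders are served in some trial. The error probability is at most $e^{-2}<1/3$. Fact~\ref{fact:disj} gives $6C/\delta\ge c_0q/2$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower-ind}]
Let
\[
\bar k=\min\left\{n,\ \sqrt{\frac m{3K(\gamma+\lambda(m))}}\right\}.
\]
We show that some prior of the stated kind has ratio at least $\bar k/8$. This is trivial if $\bar k<2$. Otherwise, let $k$ be the largest power of two with $k\le\bar k$. Put $q=C^K$ and $\ell=K\gamma k$. Then $3k(\ell+k\lambda(k))\le3Kk^2(\gamma+\lambda(m))\le m$, so Lemma~\ref{lem:partitions} provides $t=2^\ell=q^k$ plans. Use the prior of Lemma~\ref{lem:pair}, under which the bidders are independent and identically distributed.

The first $k$ bidders accept a common plan with probability $1-(1-q^{-k})^{t}\ge1-1/e$. Hence $\E[\opt(v)]\ge k/2$.

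Let $W$ be the number of bidders served by a protocol. Every non-negative integer satisfies $W\le1+\binom W2$. By Lemma~\ref{lem:pair} and \eqref{eq:K},
\[
\E[W]\le1+\binom n2\frac{12C}{c_0q}\le1+\frac{6C^2}{c_0C^K}\le2.
\]
The ratio of this prior is at least $k/4\ge\bar k/8$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:lower-cor} and Corollary~\ref{cor:tradeoff}}\label{app:lower-cor}

\begin{proof}[Proof of Theorem~\ref{thm:lower-cor}]
With $C$ and $K$ as above, let
\[
\bar k=\min\left\{n,\ \frac m{6K\gamma},\ \sqrt{\frac m{6\lambda(m)}}\right\}.
\]
We show that $\acor\ge\bar k/4$, and we may assume $\bar k\ge2$. Let $k$ be the largest power of two with $k\le\bar k$, and put $\ell=K\gamma$. Both $3k\ell$ and $3k^2\lambda(k)$ are at most $m/2$, so Lemma~\ref{lem:partitions} provides $t=C^K$ plans. Give the first $k$ bidders valuations of the form \eqref{eq:valuation}, and give all other bidders the zero valuation. Let $\mathcal Y$ be the set of profiles in which $X_1,\dots,X_k$ are uniquely intersecting. Every profile in $\mathcal Y$ has optimal welfare $k$.

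We claim that, under some prior on $\mathcal Y$, every protocol has expected welfare at most $2$. Suppose not. There are finitely many profiles and finitely many deterministic protocols with at most $C$ bits. By the minimax theorem, some randomized protocol has expected welfare at least $2$ at every profile in $\mathcal Y$. Since welfare is at most $k$, it serves two or more bidders with probability at least $1/k$ at each such profile. By \eqref{eq:served}, it never does so when the sets are pairwise disjoint.

Run this protocol $2k$ times, and after each run let the $k$ bidders announce whether they are served. This distinguishes the two cases of Fact~\ref{fact:disj} with error at most $e^{-2}$, using at most $2k(C+k)\le4kC$ bits. Thus $t\le4k^2C/c_0\le4C^2/c_0$, which contradicts \eqref{eq:K}. The claim follows, and $\acor\ge k/2\ge\bar k/4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tradeoff}]
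Let $c\le1$ be a constant for which Theorems~\ref{thm:lower-ind} and~\ref{thm:lower-cor} both hold, and put $c_1=2/c$, so that $cn\ge2\alpha$. Let $m$ be large.

For product priors, take the largest even $\gamma\le c^2m/(8\alpha^2)$. Since $m/\alpha^2\ge m^{2\varepsilon}$, Assumption~\ref{ass:budget} holds and $\gamma\ge\lambda(m)$. Theorem~\ref{thm:lower-ind} gives $\aind\ge2\alpha$, so $2^\gamma$ bits do not suffice. For the upper bound, take the smallest even $\gamma\ge200^2m\log(en)/\alpha^2$. If $\gamma\le m$, Theorem~\ref{thm:upper} applies. Otherwise, the bidders can report their full valuations with $nb2^m=2^{O(\gamma)}$ bits.

For correlated priors, take the largest even $\gamma\le cm/(2\alpha)$. Assumption~\ref{ass:budget} again holds, and $c\sqrt{m/\lambda(m)}\ge2\alpha$. Theorem~\ref{thm:lower-cor} gives $\acor\ge2\alpha$, which also rules out a worst-case ratio of $\alpha$. The matching upper bound is Fact~\ref{fact:upper} with $g=\Theta(m/\alpha)$, or full revelation when this exceeds $m$.
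\end{proof}

\begin{thebibliography}{99}\small

\bibitem[Babai et~al.(1986)]{BFS1986}
Babai, L., P. Frankl and J. Simon (1986). Complexity classes in communication complexity theory. \emph{FOCS}.

\bibitem[Bauer et~al.(2018)]{BFM2018}
Bauer, B., P. Farshim and S. Mazaheri (2018). Combiners for backdoored random oracles. \emph{CRYPTO}.

\bibitem[Behrend(1946)]{Behrend1946}
Behrend, F.~A. (1946). On sets of integers which contain no three terms in arithmetical progression. \emph{Proceedings of the National Academy of Sciences} 32.

\bibitem[Bergemann and V\"alim\"aki(2010)]{BergemannValimaki2010}
Bergemann, D. and J. V\"alim\"aki (2010). The dynamic pivot mechanism. \emph{Econometrica} 78.

\bibitem[Blumrosen and Nisan(2005)]{BlumrosenNisan2005}
Blumrosen, L. and N. Nisan (2005). On the computational power of iterative auctions. \emph{EC}.

\bibitem[Boucheron et~al.(2013)]{BLM2013}
Boucheron, S., G. Lugosi and P. Massart (2013). \emph{Concentration Inequalities}. Oxford University Press.

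\bibitem[Chatterjee and Diaconis(2018)]{ChatterjeeDiaconis2018}
Chatterjee, S. and P. Diaconis (2018). The sample size required in importance sampling. \emph{Annals of Applied Probability} 28.

\bibitem[Correa and Cristi(2023)]{CorreaCristi2023}
Correa, J. and A. Cristi (2023). A constant factor prophet inequality for online combinatorial auctions. \emph{STOC}.

\bibitem[Dershowitz et~al.(2021)]{DOR2021}
Dershowitz, N., R. Oshman and T. Roth (2021). The communication complexity of multiparty set disjointness under product distributions. \emph{STOC}.

\bibitem[Dobzinski et~al.(2014)]{DNO2014}
Dobzinski, S., N. Nisan and S. Oren (2014). Economic efficiency requires interaction. \emph{STOC}.

\bibitem[Feldman et~al.(2013)]{FFGL2013}
Feldman, M., H. Fu, N. Gravin and B. Lucier (2013). Simultaneous auctions are (almost) efficient. \emph{STOC}.

\bibitem[Feldman et~al.(2015)]{FGL2015}
Feldman, M., N. Gravin and B. Lucier (2015). Combinatorial auctions via posted prices. \emph{SODA}.

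\bibitem[Fotakis et~al.(2026)]{FPT2026}
Fotakis, D., C. Platanos and T. Tolias (2026). A nearly tight lower bound for matroid intersection prophet inequalities. arXiv:2609.20696.

\bibitem[Gargano et~al.(1993)]{GKV1993}
Gargano, L., J. K\"orner and U. Vaccaro (1993). Sperner capacities. \emph{Graphs and Combinatorics} 9.

\bibitem[Gronemeier(2009)]{Gronemeier2009}
Gronemeier, A. (2009). Asymptotically optimal lower bounds on the NIH-multi-party information complexity of the AND-function and disjointness. \emph{STACS}.

\bibitem[Groves(1973)]{Groves1973}
Groves, T. (1973). Incentives in teams. \emph{Econometrica} 41.

\bibitem[Halld\'orsson et~al.(2002)]{HIMT2002}
Halld\'orsson, M.~M., K. Iwama, S. Miyazaki and S. Taketomi (2002). Online independent sets. \emph{Theoretical Computer Science} 289.

\bibitem[Kalyanasundaram and Schnitger(1992)]{KS1992}
Kalyanasundaram, B. and G. Schnitger (1992). The probabilistic communication complexity of set intersection. \emph{SIAM Journal on Discrete Mathematics} 5.

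\bibitem[Lehmann et~al.(2002)]{LOS2002}
Lehmann, D., L.~I. O'Callaghan and Y. Shoham (2002). Truth revelation in approximately efficient combinatorial auctions. \emph{Journal of the ACM} 49.

\bibitem[Massey(1990)]{Massey1990}
Massey, J.~L. (1990). Causality, feedback and directed information. \emph{ISITA}.

\bibitem[Mikkelsen(2016)]{Mikkelsen2016}
Mikkelsen, J.~W. (2016). Randomization can be as helpful as a glimpse of the future in online computation. \emph{ICALP}.

\bibitem[Nisan(2002)]{Nisan2002}
Nisan, N. (2002). The communication complexity of approximate set packing and covering. \emph{ICALP}.

\bibitem[Nisan and Segal(2006)]{NisanSegal2006}
Nisan, N. and I. Segal (2006). The communication requirements of efficient allocations and supporting prices. \emph{Journal of Economic Theory} 129.

\bibitem[Parkes and Singh(2003)]{ParkesSingh2003}
Parkes, D.~C. and S. Singh (2003). An MDP-based approach to online mechanism design. \emph{NIPS}.

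\bibitem[Qiu(2026)]{Qiu2026}
Qiu, F.~V. (2026). The hardness of dominant strategy mechanism design, revisited. arXiv:2610.06773.

\bibitem[Qiu and Weinberg(2024)]{QiuWeinberg2024}
Qiu, F.~V. and S.~M. Weinberg (2024). Settling the communication complexity of VCG-based mechanisms for all approximation guarantees. \emph{STOC}. arXiv:2404.00831.

\bibitem[Razborov(1992)]{Razborov1992}
Razborov, A.~A. (1992). On the distributional complexity of disjointness. \emph{Theoretical Computer Science} 106.

\bibitem[Roughgarden(2014)]{Roughgarden2014}
Roughgarden, T. (2014). Barriers to near-optimal equilibria. \emph{FOCS}.

\end{thebibliography}

\end{document}
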